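\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Borel's Conjecture can hold in all topological groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{{\bf Theorem}}
\newtheorem{proposition}[theorem]{{\bf Proposition}}
\newtheorem{lemma}[theorem]{{\bf Lemma}}
\newtheorem{corollary}[theorem]{{\bf Corollary}}
\newtheorem{problem}{{\bf Problem}}

\newcommand{\BC}{{\sf BC}}
\newcommand{\KH}{{\sf KH}}
\newcommand{\CC}{{\sf CC}}
\newcommand{\MM}{{\sf MM}}
\newcommand{\ZFC}{{\sf ZFC}}
\newcommand{\Col}{{\sf Col}}
\newcommand{\ran}{{\sf ran}}
\newcommand{\poset}{{\mathbb P}}
\newcommand{\identity}{{\mathbf 1}}
\newcommand{\pf}{\par\noindent{\bf Proof:} }
\newcommand{\epf}{ $\Box$\par\medskip}

\begin{document}

\begin{abstract}
For each infinite cardinal $\kappa$, Galvin and Scheepers formulated a generalization $\BC_\kappa$ of Borel's Conjecture. They asked whether it can hold at all $\kappa$ at once, even just for the groups $^\kappa 2$. We show that it can:
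\begin{enumerate}
\item If it is consistent that there is a supercompact cardinal with an inaccessible cardinal above it, then $(\forall\kappa)\BC_\kappa$ is consistent.
\item Martin's Maximum implies $(\kappa^+,\kappa)\twoheadrightarrow(\aleph_1,\aleph_0)$ for every uncountable cardinal $\kappa$, regular or singular. This is the main step towards (1).
\item $\BC_{\aleph_0}+\BC_{\aleph_1}$ is equiconsistent with one inaccessible cardinal.
\end{enumerate}
\end{abstract}

\maketitle

A metric space has \emph{strong measure zero} if, whatever positive reals $\epsilon_n$, $n<\omega$, are given, it can be covered by sets $U_n$ of diameter at most $\epsilon_n$. Borel's Conjecture \cite{Borel}, denoted $\BC$, says that all such sets of reals are countable. Its consistency is due to Laver \cite{Laver}. In a topological group $(G,*)$ translates take over the role of small sets: $X\subseteq G$ is \emph{Rothberger bounded} if for every sequence $(U_n:n<\omega)$ of neighborhoods of the identity $\identity$ there are $g_n\in G$ with $X\subseteq\bigcup_n g_n*U_n$. The group is \emph{$\aleph_0$-bounded} if countably many translates of any neighborhood of $\identity$ suffice to cover it. Galvin and Scheepers \cite{GS} studied the statement
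\begin{quote}
$\BC_\kappa$: In $\aleph_0$-bounded groups of weight $\kappa$, no Rothberger bounded set has more than $\kappa$ elements.
\end{quote}
The instance $\BC_{\aleph_0}$ is equivalent to $\BC$. They obtained the consistency of $\BC_{\aleph_0}+\BC_{\aleph_1}$ from a $1$-inaccessible cardinal, of $\BC_{\aleph_\omega}$ from a $2$-huge cardinal, and of $\BC_\kappa$ for a proper class of $\kappa$ of countable cofinality from a $3$-huge cardinal. Their Problem 5 asks if any large cardinal axiom gives the consistency of the conjecture for all the groups $^\kappa2$ simultaneously. Scheepers \cite{Scheepers} later showed, from an inaccessible cardinal, that an uncountable instance can hold while $\BC$ fails.

The results of \cite{GS} on singular cardinals go through the following form of Chang's Conjecture, which we abbreviate $\CC(\kappa)$:
\[
(\kappa^+,\kappa)\twoheadrightarrow(\aleph_1,\aleph_0).
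\]
Levinski, Magidor and Shelah \cite{LMS} proved $\CC(\aleph_\omega)$ consistent, and Hayut \cite{Hayut} brought the hypothesis below a supercompact cardinal. From a huge cardinal Eskew and Hayut \cite{EH1} obtained $\CC(\kappa)$ for all regular uncountable $\kappa$ at once. In \cite{EH2} they treated all singular cardinals below $\aleph_{\omega^\omega}$ and, for a fixed pair on the right of the arrow, those in certain longer bounded intervals. The associated Kurepa hypotheses are studied by Golshani \cite{Golshani} and Wu \cite{Wu}. The remaining obstacle is to treat all singular cardinals in a single model. We show that Martin's Maximum, $\MM$, does this.

\begin{theorem}\label{mainCC}
$\MM$ implies that $\CC(\kappa)$ holds for every uncountable cardinal $\kappa$.
\end{theorem}

Although $\MM$ contradicts $\BC$, one further forcing gives the full conjecture, and $\aleph_0$-boundedness turns out not to be needed.

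\begin{theorem}\label{mainBC}
Suppose it is consistent that there is a supercompact cardinal with an inaccessible cardinal above it. Then the following is consistent: For every infinite cardinal $\kappa$, each Rothberger bounded subset of a topological group of character at most $\kappa$ has cardinality at most $\kappa$. In particular, $\ZFC+(\forall\kappa)\BC_\kappa$ is consistent.
\end{theorem}

Section 1 reduces the topological statement to combinatorics. Section 2 contains the main tool: under $\MM$, if the universe is iterated by the nonstationary ideal in a generic extension, then every set in that extension is generic over the iterate. For a single ultrapower this adapts a recent idea of Poveda \cite{Poveda}; what we add is the passage to transfinite iterations. Theorem \ref{mainCC} is proved in Section 3 and Theorem \ref{mainBC} in Section 4. All groups are Hausdorff, and ``generic'' always refers to set forcing.

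\section{Rothberger bounded sets and Kurepa families.}

Let $\kappa$ be uncountable. As in \cite{GS}, $\KH(\kappa,\aleph_1)$ says that there is a family $\mathcal F$ of more than $\kappa$ subsets of $\kappa$ such that $\{F\cap A:F\in\mathcal F\}$ is countable for each countable $A\subseteq\kappa$. For $\kappa=\aleph_1$ this is equivalent to the existence of a Kurepa tree.

The statement $\CC(\kappa)$ means that each structure of size $\kappa^+$ for a countable language, with a distinguished predicate of size $\kappa$, has an elementary substructure of size $\aleph_1$ in which that predicate is countable. By Rowbottom \cite{Rowbottom} it is equivalent to the following:
\begin{quote}
For each $f:[\kappa^+]^{<\aleph_0}\to\kappa$ there is an uncountable $Y\subseteq\kappa^+$ such that $f$ takes only countably many values on $[Y]^{<\aleph_0}$.
\end{quote}
The next lemma is well known.

\begin{lemma}\label{CCKH}
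$\CC(\kappa)$ implies $\neg\KH(\kappa,\aleph_1)$.
\end{lemma}
\pf Given distinct sets $F_\alpha\subseteq\kappa$, $\alpha<\kappa^+$, let $f(\{\alpha,\beta\})$ be a point of $F_\alpha\triangle F_\beta$. Take an uncountable $Y$ for which $A=f[[Y]^2]$ is countable. The sets $F_\alpha\cap A$, $\alpha\in Y$, are distinct.\epf

For $\aleph_0$-bounded groups the following is proved in \cite[Section 3]{GS}. We use the same argument, with pseudometrics in place of an embedding into a product.

\begin{proposition}\label{reduction}
Assume $\BC$. Let $\kappa$ be $\aleph_0$, or an uncountable cardinal for which $\KH(\kappa,\aleph_1)$ fails. If $X$ is a Rothberger bounded subset of a group of character at most $\kappa$, then $|X|\le\kappa$.
\end{proposition}
\pf Each neighborhood of $\identity$ includes a ball about $\identity$ for some continuous left-invariant pseudometric \cite[Section 3.3]{AT}. So there are such pseudometrics $d_\alpha\le 1$, $\alpha<\kappa$, which together separate points. For $A\subseteq\kappa$ and $x,y\in X$ write $x\sim_A y$ if $d_\alpha(x,y)=0$ for all $\alpha\in A$.

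If $A=\{\alpha_n:n<\omega\}$, then $d=\sum_n2^{-n}d_{\alpha_n}$ is continuous and left-invariant. Applying Rothberger boundedness to $d$-balls about $\identity$, we see that the metric space $(X/{\sim_A},d)$ has strong measure zero. Carlson \cite{Carlson} proved that under $\BC$ every such metric space is countable. Thus $\sim_A$ has countably many classes whenever $A$ is countable. This settles the case $\kappa=\aleph_0$.

For uncountable $\kappa$, let $I$ be the set of pairs $(\alpha,C)$ where $\alpha<\kappa$ and $C$ is a class of $\sim_{\{\alpha\}}$. Then $|I|\le\kappa$, and the sets $F_x=\{(\alpha,C)\in I:x\in C\}$, $x\in X$, are distinct. If $J\subseteq I$ is countable and $A$ is the set of its first coordinates, then $F_x\cap J$ depends only on the $\sim_A$-class of $x$. Hence $|X|>\kappa$ would give $\KH(\kappa,\aleph_1)$.\epf

\section{Iterated generic ultrapowers.}

A partially ordered set is \emph{stationary set preserving} if it forces that all stationary subsets of $\omega_1$ from the ground model remain stationary. $\MM$ asserts that for any $\aleph_1$ dense subsets of such a partially ordered set there is a filter meeting them all.

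\begin{theorem}[Foreman, Magidor, Shelah \cite{FMS}]\label{FMSth}
If $\delta$ is supercompact, then a partially ordered set of size $\delta$ forces $\MM$. Moreover, $\MM$ implies:
\begin{enumerate}
\item $2^{\aleph_1}=\aleph_2$.
\item The nonstationary ideal on $\omega_1$ is $\aleph_2$-saturated.
\item If $\omega_1\subseteq A$ and $T\subseteq[A]^{\aleph_0}$ is stationary, then there is a set $Z$ of size $\aleph_1$ such that $\omega_1\subseteq Z\subseteq A$ and $T\cap[Z]^{\aleph_0}$ is stationary in $[Z]^{\aleph_0}$.
\end{enumerate}
\end{theorem}

\emph{For the rest of this section assume that the ground model $V$ satisfies} (2) \emph{and} (3).

Let $\mathbb S$ be the set of stationary subsets of $\omega_1$, ordered by inclusion. A $V$-generic $G\subseteq\mathbb S$ is a $V$-normal ultrafilter. By (2) the ultrapower of $V$ by $G$ is well-founded. This gives an elementary embedding $j:V\to M\subseteq V[G]$, with $M$ transitive, which has critical point $\omega_1^V$ and satisfies $j(\omega_1^V)=\omega_2^V$; see \cite[Chapter 22]{Jech}.

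Poveda \cite{Poveda} forces with countable elementary submodels, ordered by end-extension, to present a rank of the universe as a generic ultrapower by the stationary tower at a supercompact cardinal. He points to De Bondt and Veli\v ckovi\'c \cite{DV} for related arguments. The next lemma transfers this idea to $\mathbb S$, and states it from the side of the ultrapower.

\begin{lemma}\label{onestep}
Let $G\subseteq\mathbb S$ be $V$-generic, with ultrapower embedding $j:V\to M$. For each $y\in V[G]$ there is a filter $H\in V[G]$, generic over $M$ for a partially ordered set which is countably closed in $M$, such that $y\in M[H]$.
\end{lemma}
\pf In $V$ choose an ordinal $\theta>\omega_1$ of cofinality $\omega$ such that $y$ has a name in $V_\theta$, and let $(\theta_n:n<\omega)$ be increasing and cofinal in $\theta$. Let $\mathbb X$ be the set of countable $N\prec V_\theta$, where
\[
N'\le N\quad\mbox{if}\quad N'\supseteq N\mbox{ and }N'\cap\omega_1=N\cap\omega_1.
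\]
Taking unions shows that $\mathbb X$ is countably closed. Let $\mathcal Z\in V$ be the set of all $Z\prec V_\theta$ of size $\aleph_1$ with $\omega_1\subseteq Z$.

Write $Z\in\mathcal Z$ as the union of a continuous increasing chain $(Z_\xi:\xi<\omega_1)$ of countable sets. By normality the function $\xi\mapsto Z_\xi$ represents $j[Z]$. Since $Z_\xi\in\mathbb X$ for club many $\xi$, we have $j[Z]\in j(\mathbb X)$. Also $j[Z]\cap j(\omega_1^V)=\omega_1^V$. Therefore $\{j[Z]:Z\in\mathcal Z\}$ is a directed subset of $j(\mathbb X)$. Let $H$ be the filter it generates.

We show that $H$ is $M$-generic. Each dense open subset of $j(\mathbb X)$ in $M$ is represented by a sequence $(D_\xi:\xi<\omega_1)\in V$ of dense open subsets of $\mathbb X$. Working in $V$, fix such a sequence and any $S\in\mathbb S$. We claim that
\[
T=\{N\in\mathbb X: N\cap\omega_1\in S\mbox{ and }N\in D_{N\cap\omega_1}\}
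\]
is stationary in $[V_\theta]^{\aleph_0}$. Let $F:[V_\theta]^{<\aleph_0}\to V_\theta$ be given. It is the union of the functions $F_n=F\cap V_{\theta_n}$, and each $F_n$ is an element of $V_\theta$. Choose $N\in\mathbb X$ containing every $F_n$, with $\xi=N\cap\omega_1\in S$. Then choose $N'\le N$ in $D_\xi$. Now $N'\in T$, and $N'$ is closed under $F$ because it is elementary and contains every $F_n$. This proves the claim.

Take $Z$ for $T$ as in (3), and write it as the union of a chain $(Z_\xi:\xi<\omega_1)$ as above. Then
\[
S'=\{\xi<\omega_1: Z_\xi\cap\omega_1=\xi\mbox{ and }Z_\xi\in T\}
\]
is a stationary subset of $S$. In particular $Z$ is the union of an elementary chain, so $Z\in\mathcal Z$. As $Z_\xi\in D_\xi$ for all $\xi\in S'$, the condition $S'$ forces that $j[Z]$ belongs to the set represented by $(D_\xi:\xi<\omega_1)$. Since $S$ was arbitrary, $G$ contains such a condition. So $H$ is $M$-generic.

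The model $M[H]$ contains $\bigcup H=j[V_\theta]$. Taking the transitive collapse, it contains $V_\theta$ and $j\restriction V_\theta$. It thus contains $G=\{S\in\mathbb S:\omega_1^V\in j(S)\}$ and a name for $y$, and so it contains $y$.\epf

Let $W$ be a generic extension of $V$. An \emph{iteration of $V$ of length $\alpha$} in $W$ is a sequence $(G_\beta:\beta<\alpha)\in W$ which determines models $M_\beta$ and commuting elementary embeddings $j_{\beta\gamma}:M_\beta\to M_\gamma$, for $\beta\le\gamma\le\alpha$, as follows:
\begin{itemize}
\item $M_0=V$;
\item $G_\beta$ is $M_\beta$-generic for $j_{0\beta}(\mathbb S)$, and $j_{\beta,\beta+1}$ is the ultrapower embedding given by $G_\beta$;
\item direct limits are taken at limit ordinals.
\end{itemize}
We call $j_{0\alpha}$ \emph{the embedding} of the iteration. It is a standard consequence of (2) that all the $M_\beta$ are well-founded (apply \cite[Lemma 3.10]{Woodin} to large ranks of $V$), and we take them to be transitive. The models and maps are uniformly definable from the sequence and a predicate for $V$. Such a predicate is always included in the forcing language.

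\begin{lemma}\label{small}
Each element of $M_\alpha$ belongs to $j_{0\alpha}(b)$ for some $b\in V$ which has size at most $\aleph_1$ in $V$.
\end{lemma}
\pf We use induction on $\alpha$; only the successor step needs an argument. Let $y\in M_{\beta+1}$ be represented by a function $f\in M_\beta$ with domain $\omega_1^{M_\beta}$. Take $b$ of size at most $\aleph_1$ with $f\in j_{0\beta}(b)$. We may assume that $b$ consists of functions with domain $\omega_1$. Let $b'$ be the union of their ranges. Then $|b'|\le\aleph_1$ and $\ran(f)\subseteq j_{0\beta}(b')$, so $y\in j_{0,\beta+1}(b')$.\epf

Say that $x\in W$ is \emph{generic over} an inner model $M$ of $W$ if $x\in M[h]$ for some filter $h\in W$ which is $M$-generic for a partially ordered set in $M$. The last step of the next proof is the argument for Bukovsk\'y's theorem \cite{Bukovsky}, in the form using infinitary formulas found in \cite{FFS}.

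\begin{theorem}\label{generic}
Let $W$ be a generic extension of $V$, and let $(G_\beta:\beta<\alpha)$ be an iteration of $V$ in $W$. Then every element of $W$ is generic over $M_\alpha$.
\end{theorem}
\pf We argue in $W$ by induction on $\alpha$. The case $\alpha=0$ is trivial. Since every set is coded by a set of ordinals, it is enough to consider a set of ordinals $x\in W$.

\medskip
\noindent\underline{$\alpha=\beta+1$:} By the induction hypothesis $x$ and $G_\beta$ lie in a generic extension $M_\beta[h]\subseteq W$. By the intermediate model theorem \cite[Chapters 15 and 16]{Jech} we have $M_\beta[h]=M_\beta[G_\beta][h']$, where $h'$ is generic over $M_\beta[G_\beta]$ for some $\mathbb Q\in M_\beta[G_\beta]$. Let $\dot x\in M_\beta[G_\beta]$ be a $\mathbb Q$-name for $x$. The model $M_\beta$ satisfies (2) and (3), so Lemma \ref{onestep} gives an $M_\alpha$-generic $H$ with
\[
\mathbb Q,\dot x\in M_\alpha[H]\subseteq M_\beta[G_\beta].
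\]
Then $h'$ is also generic over $M_\alpha[H]$, and $x$ lies in the two-step generic extension $M_\alpha[H][h']$ of $M_\alpha$.

\medskip
\noindent\underline{$\alpha$ a limit ordinal:} For $\beta<\alpha$ put $\mathcal I_\beta=(G_{\beta+\xi}:\beta+\xi<\alpha)$. By the induction hypothesis there are $\mathbb Q_\beta\in M_\beta$ and an $M_\beta$-generic $h_\beta\subseteq\mathbb Q_\beta$ in $W$ with $x,\mathcal I_\beta\in M_\beta[h_\beta]$. Ultrapowers and direct limits are absolute. So in $M_\beta[h_\beta]$ the sequence $\mathcal I_\beta$ is an iteration of the ground model $M_\beta$, and its embedding is $j_{\beta\alpha}$. Fix an ordinal $\nu>\omega_1^V$ such that $x\subseteq\nu$ and such that, for every $\beta<\alpha$, the set $\mathbb Q_\beta$ and some $\mathbb Q_\beta$-names in $M_\beta$ for $x$ and $\mathcal I_\beta$ have rank below $\nu$.

\medskip
\noindent\emph{Step 1: A theory in $V$.} Work in $V$, and put $\chi=|V_\nu|$. Let $\mathcal L$ be the set of propositional formulas built from variables $v_\xi$, $\xi<\nu$, by negations and by disjunctions of at most $\chi$ formulas. A set of ordinals $y$, in any outer model, evaluates such formulas by making $v_\xi$ true exactly when $\xi\in y$. We claim that each $\Gamma\subseteq\mathcal L$ has a subset $B(\Gamma)$ of size at most $\chi$ with the following property:
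\begin{itemize}
\item[$(*)$] Whenever $\mathbb Q\in V_\nu$ is a partially ordered set and $\dot y,\dot{\mathcal J}\in V_\nu$ are $\mathbb Q$-names, $\mathbb Q$ forces: if $\dot{\mathcal J}$ is an iteration of the ground model with embedding $k$, and $\dot y$ satisfies a member of $k(\Gamma)$, then $\dot y$ satisfies a member of $k(B(\Gamma))$.
\end{itemize}
To see this, consider the quadruples $(\mathbb Q,\dot y,\dot{\mathcal J},q)$ with $\mathbb Q,\dot y,\dot{\mathcal J}$ as in $(*)$ and $q\in\mathbb Q$. There are at most $\chi$ of them. For each one choose, if possible, a set $b\subseteq\Gamma$ of size at most $\aleph_1$ such that $q$ forces
\begin{quote}
``$\dot{\mathcal J}$ is an iteration of the ground model, and for its embedding $k$ the set $\dot y$ satisfies a member of $k(b)$''.
\end{quote}
Let $B(\Gamma)$ be the union of the chosen sets. Suppose that the hypothesis in $(*)$ holds in an extension $V[h]$ by $\mathbb Q$, as witnessed by $\varphi\in k(\Gamma)$. By Lemma \ref{small}, $\varphi\in k(b)$ for some $b\in V$ of size at most $\aleph_1$, and we may replace $b$ by $b\cap\Gamma$. Some $q\in h$ forces the displayed statement for this $b$. So a set was chosen for $(\mathbb Q,\dot y,\dot{\mathcal J},q)$, and it gives the conclusion in $(*)$. This proves the claim.

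Fix such a function $B$ in $V$, and put
\[
\mathcal T=\Big\{\varphi\rightarrow\bigvee B(\Gamma)\;:\;\varphi\in\Gamma\subseteq\mathcal L\Big\}\subseteq\mathcal L.
\]
From now on write $j=j_{0\alpha}$ and $M=M_\alpha$.

\medskip
\noindent\emph{Step 2: $x$ satisfies $j(\mathcal T)$.} Let $\Gamma'\in M$ be a subset of $j(\mathcal L)$, and suppose that $x$ satisfies a member of $\Gamma'$. As $M$ is a direct limit, $\Gamma'=j_{\beta\alpha}(\Gamma)$ for some $\beta<\alpha$ and $\Gamma\in M_\beta$. By elementarity $(*)$ holds in $M_\beta$ for the function $j_{0\beta}(B)$ and the ordinal $j_{0\beta}(\nu)\ge\nu$. Apply it to $\mathbb Q_\beta$ and the names for $x$ and $\mathcal I_\beta$, and evaluate in $M_\beta[h_\beta]$. We find that $x$ satisfies a member of
\[
j_{\beta\alpha}\big(j_{0\beta}(B)(\Gamma)\big)=j(B)(\Gamma'),
\]
as required.

\medskip
\noindent\emph{Step 3: $x$ is generic over $M$.} In $M$, call $\varphi\in j(\mathcal L)$ \emph{consistent} if the collapse $\Col(\omega,j(\mathcal L))$ forces that some subset of $j(\nu)$ satisfies $j(\mathcal T)\cup\{\varphi\}$. Let $c$ be generic for this collapse over $W$. By homogeneity, $\varphi$ is consistent if, and only if, such a subset exists in $M[c]$. There its existence is a $\Sigma^1_1$ statement about a real coding the formulas, so it is absolute between $M[c]$ and $W[c]$. By Step 2, every formula of $j(\mathcal L)$ satisfied by $x$ is therefore consistent.

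Let $\poset\in M$ be the set of consistent formulas, preordered by letting $\varphi\le\psi$ when $\varphi\wedge\neg\psi$ is not consistent. Let $h\in W$ be the set of formulas of $j(\mathcal L)$ satisfied by $x$. By the preceding paragraph $h$ is an upward closed subset of $\poset$. It is closed under finite conjunctions, so it is a filter.

Let $\Gamma\in M$ be dense in $\poset$, and suppose that $h$ misses $\Gamma$. Then $x$ satisfies $\psi=\neg\bigvee j(B)(\Gamma)$, so $\psi\in\poset$. Choose $\varphi\in\Gamma$ with $\varphi\le\psi$, and choose $y\in M[c]$ satisfying $j(\mathcal T)\cup\{\varphi\}$. Since $\varphi\le\psi$, the set $y$ satisfies $\psi$. But $\varphi\rightarrow\bigvee j(B)(\Gamma)$ belongs to $j(\mathcal T)$, so $y$ also satisfies $\neg\psi$. This contradiction shows that $h$ is $M$-generic. Finally, $x=\{\xi<j(\nu):v_\xi\in h\}\in M[h]$.\epf

\section{Chang's Conjecture under Martin's Maximum.}

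Stationary set preserving forcings which add generic iterations were constructed directly by Claverie and Schindler \cite{CS} and by Asper\'o and Schindler \cite{AS}, building on work of Jensen. Theorem \ref{generic} lets us proceed differently. We find the desired object outside an iterate of $V$, and then pull a forcing which adds it back to $V$ by elementarity.

\begin{lemma}\label{ssp}
Assume $\MM$. Let $\kappa$ be an uncountable cardinal, let $\lambda=\kappa^+$, and let $f:[\lambda]^{<\aleph_0}\to\kappa$. Then some stationary set preserving partially ordered set forces that there are an injection $e:\omega_1\to\lambda$ and a function $u:\omega\to\kappa$ such that
\begin{equation}\label{goal}
f(e[a])\in\ran(u)\quad\mbox{for all finite }a\subseteq\omega_1.
\end{equation}
\end{lemma}
\pf First let $\kappa=\aleph_1$, and take $j:V\to M$ as in Lemma \ref{onestep}. Then $\omega_1^M=\lambda$, so $M$ contains a surjection $g:\omega\to\kappa$. By that lemma a countably closed extension of $M$ contains $e=j\restriction\lambda$ and $u=j\circ g$. For finite $a\subseteq\lambda$ we have
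\begin{equation}\label{image}
j(f)(e[a])=j(f(a))\in j[\kappa]=\ran(u).
\end{equation}
Countably closed forcing preserves stationary subsets of $\omega_1$. Thus the conclusion holds for $j(f)$ in $M$, and by elementarity it holds for $f$ in $V$.

Now let $\kappa\ge\aleph_2$. Let $g:\omega\to\kappa$ be a $\Col(\omega,\kappa)$-generic surjection and put $W=V[g]$. Then $\omega_1^W=\lambda$, and $H_{\omega_2}^V$ is countable in $W$ by Theorem \ref{FMSth}(1). In $W$ we construct an iteration of $V$ of length $\lambda$, using the customary bookkeeping from \cite{Woodin}.

In any iteration, $H_{\omega_2}^{M_\beta}$ is countable in $W$ for $\beta<\lambda$. This follows by induction, since the elements of $H_{\omega_2}^{M_{\beta+1}}$ are represented by functions in $H_{\omega_2}^{M_\beta}$. By saturation, all maximal antichains of $j_{0\beta}(\mathbb S)$ in $M_\beta$ belong to $H_{\omega_2}^{M_\beta}$. So $W$ contains an $M_\beta$-generic filter through any prescribed condition.

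In $W$ partition $\lambda$ into stationary sets $E_{\beta,n}$, for $\beta<\lambda$ and $n<\omega$. When $M_\beta$ has been constructed, list $j_{0\beta}(\mathbb S)$ as $\{S_{\beta,n}:n<\omega\}$. At stage $\gamma$, if $\gamma\in E_{\beta,n}$ with $\beta\le\gamma$, choose $G_\gamma$ to contain $j_{\beta\gamma}(S_{\beta,n})$. Otherwise choose any $M_\gamma$-generic $G_\gamma$. Put $M=M_\lambda$ and $j=j_{0\lambda}$.

The critical points $\omega_1^{M_\gamma}$, $\gamma<\lambda$, form a continuous increasing sequence of ordinals below $\lambda$. Hence $\omega_1^M=\lambda$, and $C=\{\gamma<\lambda:\omega_1^{M_\gamma}=\gamma\}$ is club. Each $S\in j(\mathbb S)$ has the form $j_{\beta\lambda}(S_{\beta,n})$. For $\gamma\in C\cap E_{\beta,n}$ with $\gamma\ge\beta$, the choice of $G_\gamma$ gives $\gamma\in j_{\beta,\gamma+1}(S_{\beta,n})$. As $j_{\gamma+1,\lambda}$ fixes $\gamma$, we get $\gamma\in S$. Thus every member of $j(\mathbb S)$ is stationary in $W$.

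By Theorem \ref{generic} there are $\poset\in M$ and an $M$-generic $h\subseteq\poset$ in $W$ such that $M[h]$ contains $e=j\restriction\lambda$ and $u=j\circ g$. Here $e$ is an injection of $\omega_1^M$ into $j(\lambda)$, and (\ref{image}) holds as before. Since $M[h]\subseteq W$, every member of $j(\mathbb S)$ is stationary in $M[h]$. So some $p\in h$ forces over $M$ both that stationary subsets of $\omega_1$ are preserved and that functions as in (\ref{goal}) exist for $j(f)$. The part of $\poset$ below $p$ witnesses the conclusion for $j(f)$ in $M$. By elementarity the conclusion holds for $f$ in $V$.\epf

\noindent{\bf Proof of Theorem \ref{mainCC}:} Let $f:[\kappa^+]^{<\aleph_0}\to\kappa$ be given. Take a partially ordered set as in Lemma \ref{ssp}, with names $\dot e$ and $\dot u$. Consider the following $\aleph_1$ dense sets:
\begin{itemize}
\item for $\xi<\omega_1$, the conditions deciding $\dot e(\xi)$;
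\item for $n<\omega$, the conditions deciding $\dot u(n)$;
\item for finite $a\subseteq\omega_1$, the conditions which for some $n$ force $f(\dot e[a])=\dot u(n)$.
\end{itemize}
By $\MM$ some filter meets them all. The values it decides form an injection $e:\omega_1\to\kappa^+$ and a function $u:\omega\to\kappa$ in $V$ which satisfy (\ref{goal}). Then $Y=\ran(e)$ is uncountable, and $f$ takes only countably many values on $[Y]^{<\aleph_0}$.\epf

\section{Consistency results}

\subsection{Consistency of $\BC_{\aleph_0}+\BC_{\aleph_1}$ from one inaccessible cardinal.}

We use the iteration of \cite[Section 4.2]{GS}, leaving out the steps which specialize trees. The following familiar diagonal argument shows that they can be dispensed with. An \emph{$\omega_1$-tree} has height $\omega_1$ and countable levels, and \emph{branch} means cofinal branch.

\begin{lemma}\label{branch}
Let $T$ be an $\omega_1$-tree. Let $\poset_\gamma$ be a countable support iteration of proper partially ordered sets, each of which is forced to add no branch to $T$. Then $\poset_\gamma$ adds no branch to $T$.
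\end{lemma}
\pf We use induction on $\gamma$. Successor steps are immediate, so let $\gamma$ be a limit ordinal. Suppose that $p$ forces $\dot b$ to be a branch not in $V$. By the induction hypothesis $p$ forces that $\dot b\notin V[\dot G_\beta]$ for all $\beta<\gamma$.

For a large regular $\chi$ take a countable $N\prec H_\chi$ containing the objects just mentioned. List the nodes of height $N\cap\omega_1$ as $\{t_n:n<\omega\}$. Let $0=\gamma_0<\gamma_1<\cdots$ be cofinal in $N\cap\gamma$. Follow the proof that properness is preserved \cite[Chapter 31]{Jech}. It constructs $(N,\poset_{\gamma_n})$-generic conditions $q_n$ with $q_{n+1}\restriction\gamma_n=q_n$, and $\poset_{\gamma_n}$-names $\dot p_n$, such that $q_n$ forces
\[
\dot p_n\in N\cap\poset_\gamma,\qquad \dot p_n\restriction\gamma_n\in\dot G_{\gamma_n},\qquad \dot p_n\le\dot p_{n-1},
\]
where $\dot p_{-1}$ names $p$. Here $q_n$ is chosen first, forcing $\dot p_{n-1}\restriction\gamma_n\in\dot G_{\gamma_n}$, and $\dot p_n$ may then be any name with the displayed properties. The condition $q=\bigcup_nq_n$ forces every $\dot p_n$ into the generic filter.

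We choose $\dot p_n$ as follows. Let $G_{\gamma_n}$ be generic and contain $q_n$. In the quotient $\poset_\gamma/G_{\gamma_n}$ the condition $p_{n-1}$ forces $\dot b$ to be new. So it has two extensions there which force different nodes of the same height into $\dot b$. By elementarity these extensions and nodes can be found in $N[G_{\gamma_n}]\cap V=N$. One of the two nodes is not below $t_n$; let $p_n$ be the corresponding extension.

Then $q$ forces that $\dot b$ is a branch which contains no $t_n$, and this is impossible.\epf

\begin{theorem}\label{bottom}
Let $\sigma$ be inaccessible. There is a proper partially ordered set of size $\sigma$, with the $\sigma$-chain condition, which forces $\sigma=\aleph_2$, $\BC$ and $\neg\KH(\aleph_1,\aleph_1)$.
\end{theorem}
\pf Let $\poset_\sigma$ be the countable support iteration which at stage $\alpha$ first collapses $\omega_1+\alpha$ to $\omega_1$ with countable conditions and then adds a Mathias real. The following facts are standard \cite{Baumgartner, Shelah}. The iteration is proper, $|\poset_\alpha|<\sigma$ for $\alpha<\sigma$, and $\poset_\sigma$ has size $\sigma$ and the $\sigma$-chain condition. It forces $\sigma=\aleph_2$. Each subset of $\omega_1$ in the extension lies in some $V[G_\alpha]$ with $\alpha<\sigma$, and over $V[G_\alpha]$ the remaining forcing is again a countable support iteration of such iterands.

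$\BC$ holds for the same reason as in \cite[Section 4.2]{GS}. A set of $\aleph_1$ reals lies in some $V[G_\alpha]$. After the next Mathias real it does not have strong measure zero. The remaining forcing has the Laver property, and so it preserves this fact. For these results see \cite{BJ, Baumgartner}.

Let $T$ be an $\omega_1$-tree in the extension. We may assume that $T\in V[G_\alpha]$ with $\alpha<\sigma$, where it has fewer than $\sigma$ branches. Neither countably closed forcing nor forcing which is a countable union of centered sets adds branches to $\omega_1$-trees. Mathias forcing is equivalent to a forcing of the first kind followed by one of the second kind. By Lemma \ref{branch}, applied in $V[G_\alpha]$, no further branch of $T$ is added. So $T$ has at most $\aleph_1$ branches in the final model.\epf

\begin{corollary}
$\ZFC+\BC_{\aleph_0}+\BC_{\aleph_1}$ is consistent if, and only if, it is consistent that there is an inaccessible cardinal.
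\end{corollary}
\pf One direction follows from Theorem \ref{bottom} and Proposition \ref{reduction}. The other is in \cite[Section 3]{GS}.\epf

\subsection{Consistency of $(\forall\kappa)\BC_\kappa$.}

It remains to see that Chang's Conjecture survives the forcing of Theorem \ref{bottom}. Preservation lemmas of this type go back to \cite{LMS}.

\begin{lemma}\label{preserve}
Let $\sigma$ be inaccessible, and let $\poset$ be proper, of size $\sigma$, with the $\sigma$-chain condition. If $\kappa\ge\sigma$ and $\CC(\kappa)$ holds, then $\poset$ forces $\CC(\kappa)$.
\end{lemma}
\pf The cardinals $\aleph_1$, $\kappa$ and $\kappa^+$ are preserved. Let $\dot f$ name a function from $[\kappa^+]^{<\aleph_0}$ to $\kappa$, and let $p\in\poset$. The set $\mathcal A$ of maximal antichains of $\poset$ has size at most $\sigma^{<\sigma}=\sigma$.

Let $\chi$ be large and regular. Apply $\CC(\kappa)$ to an elementary submodel of $H_\chi$ of size $\kappa^+$ which includes $\kappa^+$, with constants for $\kappa,\poset,p,\dot f$. We obtain $Y\prec H_\chi$ containing these objects, with $Y\cap\kappa$ countable and $Y\cap\kappa^+$ uncountable. (To ensure the latter, add to the structure a bijection between its universe and $\kappa^+$.) As $Y$ contains an injection of $\mathcal A$ into $\kappa$, the set $Y\cap\mathcal A$ is countable. Choose a countable $N\prec Y$ with $\poset,p\in N$ and $Y\cap\mathcal A\subseteq N$, and choose an $(N,\poset)$-generic $q\le p$.

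Let $a$ be a finite subset of $Y\cap\kappa^+$. Some $A\in Y\cap\mathcal A$ consists of conditions deciding $\dot f(a)$. Since $A\in N$, the condition $q$ forces that the generic filter meets $A\cap N$. Each member of $A\cap N$ is in $Y$, so the value it gives to $\dot f(a)$ is in $Y\cap\kappa$. Thus $q$ forces that $\dot f$ maps $[Y\cap\kappa^+]^{<\aleph_0}$ into the countable set $Y\cap\kappa$.\epf

\noindent{\bf Proof of Theorem \ref{mainBC}:} Let $\delta$ be supercompact and let $\sigma>\delta$ be inaccessible. Force $\MM$ as in Theorem \ref{FMSth}. Then $\sigma$ is still inaccessible, and by Theorem \ref{mainCC} we have $\CC(\kappa)$ for all uncountable $\kappa$. Now force with the partially ordered set of Theorem \ref{bottom}.

In the resulting model $\sigma=\aleph_2$, $\BC$ holds, and $\KH(\aleph_1,\aleph_1)$ fails. By Lemma \ref{preserve}, $\CC(\kappa)$ holds for every $\kappa\ge\aleph_2$. By Lemma \ref{CCKH}, $\KH(\kappa,\aleph_1)$ thus fails for every uncountable $\kappa$. So Proposition \ref{reduction} applies to every infinite $\kappa$. Since the character of a group does not exceed its weight, $\BC_\kappa$ holds for all $\kappa$.\epf

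\section{Questions}

Theorem \ref{mainCC} gives the consistency of $\CC(\kappa)$ for all uncountable $\kappa$ from a supercompact cardinal alone. The inaccessible cardinal in Theorem \ref{mainBC} serves only to obtain $\BC$ without creating a Kurepa tree.

\begin{problem}
Does every model of $\MM$ have a generic extension which satisfies $(\forall\kappa)\BC_\kappa$?
\end{problem}

Large cardinals cannot be avoided: by \cite[Section 4.5]{GS}, $(\forall\kappa)\BC_\kappa$ implies Projective Determinacy. We have not closed the gap between this and our upper bound.

\begin{problem}
Can the consistency of $(\forall\kappa)\BC_\kappa$ be proved from a hypothesis weaker than a supercompact cardinal?
\end{problem}

\end{document}
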